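\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}

\begin{document}
\title[Uniqueness for the Yamabe equation]{Global uniqueness for the Yamabe equation on Berger spheres and nonnegatively curved homogeneous three-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a non-round homogeneous metric $g$ on $\Sp^3$ which is a Berger metric or has nonnegative sectional curvature. We prove that every metric of constant scalar curvature conformal to $g$ is a constant multiple of $g$. No symmetry, stability or energy bound is assumed. We apply this result to extend Obata's uniqueness theorem to all closed Sasakian three-manifolds of constant scalar curvature.
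\end{abstract}
\maketitle

\section{Introduction}

On a closed connected Riemannian manifold $(M^3,g)$ of constant scalar curvature $s>0$ we study the positive solutions of the Yamabe equation
\begin{equation}\label{Y}
-8\Delta u+su=su^5 .
\end{equation}
Up to scaling, the metrics $u^4g$ are all the metrics of constant scalar curvature conformal to $g$. The function $u=1$ is the \emph{trivial} solution, and the problem is to find the others. When $s\le0$ it is well known that $g$ is the only metric of constant scalar curvature in its conformal class, up to scaling (see \cite{LP}). M. Obata \cite{Obata} proved the same for Einstein metrics other than the round sphere. On the round sphere the solutions come from conformal transformations. In general uniqueness fails, as R. Schoen \cite{Schoen} showed on $\Sp^2\times\Sp^1$.

After Einstein metrics it is natural to consider homogeneous metrics on spheres. R. Bettiol and P. Piccione \cite{BP} determined the bifurcation points of the families given by the Hopf fibrations. A. Betancourt de la Parra, J. Julio-Batalla and J. Petean \cite{BJP} constructed global branches of solutions in the quaternionic and octonionic cases. They proposed the description of all solutions on homogeneous spheres as the final aim of the subject, and asked whether every solution is connected to the trivial ones.

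On $\Sp^3$ the known results are local. The trivial solution is isolated for non-round Berger metrics \cite{BP}, and E. Lauret \cite{Lauret} extended this to all non-round homogeneous metrics. This does not exclude solutions far from the constant. Global uniqueness is preserved under small perturbations of a nondegenerate solution \cite{LPZ}, but the round sphere is degenerate and cannot serve as a starting point. For related results on minimizers of the Yamabe functional see \cite{BWZ,LeBrun}.

\medskip

In this article we find all the solutions for two classes of homogeneous metrics. Let $g_x$, $x>0$, be the Berger metric obtained from the unit round metric by multiplying it by $x$ along the Hopf circles. Its scalar curvature is $8-2x$ and its sectional curvatures lie between $x$ and $4-3x$.

\begin{theorem}\label{T1}
For every $x\ne1$, any metric of constant scalar curvature conformal to $(\Sp^3,g_x)$ is a constant multiple of $g_x$.
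\end{theorem}

Up to scaling, the homogeneous metrics on $\Sp^3$ depend on two parameters. Our second result covers a region with nonempty interior, which contains a punctured neighborhood of the round metric and reaches the collapsed limit $x\to0$.

\begin{theorem}\label{T2}
Let $g$ be a non-round homogeneous metric on $\Sp^3$ with nonnegative sectional curvature. Then any metric of constant scalar curvature conformal to $g$ is a constant multiple of $g$.
\end{theorem}

For these metrics the question of \cite{BJP} therefore has a positive answer. Nontrivial solutions occur only for round metrics, where they are radial and conformal dilations join them to $u=1$. We also obtain the following applications.

\begin{corollary}\label{C1}
A closed Sasakian three-manifold of constant scalar curvature, other than the round sphere, has only one metric of constant scalar curvature in its conformal class, up to scaling.
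\end{corollary}

\begin{corollary}\label{C2}
The same conclusion holds for every closed locally homogeneous three-manifold of nonnegative sectional curvature which is not locally conformally flat.
\end{corollary}

The proofs start from Obata's integral identity. For a non-Einstein metric it contains an indefinite term involving the traceless Ricci tensor. This term is of first order in the distance to the round metric, while the gap $\lambda_1-s/2$, where $\lambda_1$ is the first eigenvalue, is only of second order. We use the invariant frame to absorb the indefinite term into squares. We then show that a nontrivial solution would make these squares too large, either by testing against linear functions or by means of a second divergence formula.

The use of Obata's identity for semilinear equations goes back to B. Gidas and J. Spruck \cite{GS} and to M.-F. Bidaut-V\'eron and L. V\'eron \cite{BVV}. It was combined with the first eigenvalue, for subcritical exponents, by J. R. Licois and L. V\'eron \cite{LV}. Adding divergence formulas adapted to a contact structure is an idea of D. Jerison and J. Lee \cite{JL}.

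\medskip

{\bf Questions}: Our results do not cover the homogeneous metrics on $\Sp^3$ with $s>0$ that have some negative sectional curvature and are not Berger metrics. Does uniqueness hold for them? Does Theorem \ref{T1} hold in every odd dimension?

\medskip

Section 2 rewrites the equation in an invariant frame. Section 3 contains the integral identities and Section 4 some a priori estimates. Theorem \ref{T2} is proved in Section 5, Theorem \ref{T1} in Section 6, and the corollaries in Section 7. The appendix collects the algebraic relations between curvature invariants used in Section 5.

\section{The Yamabe equation for homogeneous metrics on $\Sp^3$}

We identify $\Sp^3$ with the unit quaternions. Let $X_1,X_2,X_3$ be the left-invariant vector fields generated by the three imaginary units. Throughout, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$, so that $[X_j,X_k]=2X_i$. Any homogeneous metric is isometric to one for which $e_i=\sqrt{a_i}\,X_i$ is an orthonormal frame, for some constants $a_i>0$ (see \cite{Milnor,Lauret}). Write $a_i=b_jb_k$ with all $b_i>0$, and let $\mu_i=b_j+b_k-b_i$. Milnor's formulas \cite{Milnor} are
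\begin{equation}\label{conn}
\nabla_{e_i}e_i=0,\quad \nabla_{e_i}e_j=\mu_ie_k,\quad \nabla_{e_i}e_k=-\mu_ie_j,\quad \Ric(e_i)=2\mu_j\mu_k\,e_i .
\end{equation}
In particular the $e_i$ are divergence free and $\Delta=\sum a_iX_i^2$. Let $\sigma=s/2$, $\lambda=a_1+a_2+a_3$, and let $E=\Ric-\frac23\sigma g$ be the traceless Ricci tensor. Then
\begin{equation}\label{sig}
\sigma=\sum\mu_j\mu_k=4a_i-\mu_i^2\quad\text{for each }i,\qquad \lambda=\sigma+\tfrac12\sum(b_j-b_k)^2 .
\end{equation}
We assume from now on that $\sigma>0$. All integrals are taken with respect to the Riemannian measure normalized to have total mass one.

Let $\mathcal H_l$ be the space of spherical harmonics of degree $l$. It has dimension $(l+1)^2$, it is preserved by each $X_i$, and $-\sum X_i^2=l(l+2)$ on it. On $\mathcal H_1$ we have $X_i^2=-1$ and $X_jX_k+X_kX_j=0$. Since $a_i\ge\sigma/4$ by \eqref{sig},
\begin{equation}\label{spec}
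-\Delta=\lambda\ge\sigma\ \text{ on }\mathcal H_1,\qquad -\Delta\ge\tfrac{\sigma}{4}\,l(l+2)\ \text{ on }\mathcal H_l .
\end{equation}
In particular $-\Delta\ge2\sigma$ on $\mathcal H_l$ for $l\ge2$.

We fix a positive solution $u$ of \eqref{Y} and let $v=u^{-2}/\int u^{-2}$. Then $\int v=1$, and there is a constant $\rho>0$ such that
\begin{equation}\label{V}
2v\Delta v-3|\nabla v|^2+\sigma v^2=\sigma\rho .
\end{equation}
We have to prove that $v=1$. Let
\[
B=\nabla^2v-\tfrac13(\Delta v)g,\qquad H=B/v,\qquad z=\nabla v/v .
\]
We write $v_i=e_iv$, $z_i=v_i/v$, $d_i=H(e_i,e_i)$ and $h_i=H(e_j,e_k)$, so that $|H|^2=|d|^2+2\sum h_i^2$. Symmetric tensors are identified with endomorphisms.

\begin{lemma}\label{Lbasic}
We have $\nabla(\Delta v+\sigma v)=3Bz$ and $\dv B=2Bz+E\nabla v$. Moreover
\begin{equation}\label{I}
I:=\int v^2\big(|H|^2+E(z,z)\big)=\frac23\int\Delta v\,(\Delta v+\sigma v).
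\end{equation}
\end{lemma}

\begin{proof}
The first formula is the gradient of \eqref{V}. The Ricci identity gives
\[
\dv B=\tfrac23\nabla(\Delta v+\sigma v)+E\nabla v .
\]
This implies the second formula. Pairing it with $\nabla v$ and integrating by parts gives \eqref{I}.
\end{proof}

\section{Integral identities}

We begin with Obata's identity.

\begin{lemma}\label{LObata}
For every constant $\nu$,
\begin{equation}\label{O}
\nu I+\int(1-\nu v^2)\big(|H|^2+E(z,z)\big)=0 .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{Lbasic}, $\dv(v^{-2}B)=v^{-2}E\nabla v$. Hence $\dv(v^{-2}B\nabla v)=|H|^2+E(z,z)$. This gives the case $\nu=0$, and the general case follows from the definition of $I$.
\end{proof}

The next two identities convert quadratic expressions in $z$ into expressions linear in $H$.

\begin{lemma}\label{Lconv}
Let $\phi$ be a smooth function on an interval containing the range of $v$.

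{\rm(a)} If $P$ is traceless and diagonal with constant entries $P_i$ in the frame $e_i$, then
\[
\int\big(\phi(v)-v\phi'(v)\big)P(z,z)=\int\phi(v)\sum P_id_i .
\]

{\rm(b)} If $c_1+c_2+c_3=0$, then
\[
\int\phi(v)\sum c_ih_iz_i=\int\phi(v)\sum(c_j\mu_j-c_k\mu_k)z_i^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{conn}, $\dv P=0$, and (a) follows by integrating $\dv(\phi(v)Pz)$. For (b) let $F(v)=\phi(v)/v^2$. Again by \eqref{conn},
\[
e_i(Fv_jv_k)=\phi\,\big(h_jz_j+h_kz_k+\mu_i(z_k^2-z_j^2)\big)+F'v_1v_2v_3 .
\]
Multiply by $c_i$, add and integrate. The cubic terms cancel, and $c_j+c_k=-c_i$.
\end{proof}

The last identity concerns Berger metrics. The metric $g_x$ has $(a_1,a_2,a_3)=(1/x,1,1)$. With $\tau=\sqrt x$ we get
\[
\mu_2=\mu_3=\tau,\qquad \sigma=4-x,\qquad E=\varepsilon S,\qquad\text{where }\ \varepsilon=4(x-1),\quad S=e_1\otimes e_1-\tfrac13g .
\]
Let $q=h_2z_2-h_3z_3$. Lemma \ref{Lconv}(b) with $c=(0,1,-1)$ says that
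\begin{equation}\label{q}
\int\phi(v)\,q=3\tau\int\phi(v)\,S(z,z).
\end{equation}

\begin{lemma}\label{LBerger}
For the metric $g_x$,
\begin{equation}\label{second}
\int v\Big(3\tr(SH^2)+d_1|z|^2+12x\,S(z,z)+\tfrac23\varepsilon|z|^2\Big)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Define $J$ by $Je_1=0$, $Je_2=e_3$, $Je_3=-e_2$. Then $\nabla_Xe_1=-\tau JX$, and the planes containing $e_1$ have curvature $x$. Let
\[
T=\tr(SB^2),\quad L=\tfrac13\Delta v\,\langle S,B\rangle,\quad U=B(z,S\nabla v),\quad G=\tau B(e_1,J\nabla v)=\tau v^2q .
\]
Using $\dv B=2Bz+\varepsilon S\nabla v$ and $\dv S=0$ we obtain
\begin{align*}
\dv(BS\nabla v)&=T+L+2U+G+\varepsilon|S\nabla v|^2,\\
\dv\big(SB\nabla v-\langle S,B\rangle\nabla v\big)&=T-2L+2G+\sum_{a,b,c}S_{ab}(\nabla_aB_{bc}-\nabla_cB_{ab})v_c .
\end{align*}
By the Ricci identity and the formula $\frac13\nabla\Delta v=Bz-\frac\sigma3\nabla v$, the last sum equals $C-U$, where
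\[
C=x(v_2^2+v_3^2)-\tfrac13\Ric(\nabla v,\nabla v)+\tfrac\sigma3S(\nabla v,\nabla v).
\]
The eigenvalues of $\Ric$ are $2x$, $4-2x$, $4-2x$. Comparing the coefficients of $v_1^2$ and of $v_2^2+v_3^2$ gives $C+2\varepsilon|S\nabla v|^2=\frac23\varepsilon|\nabla v|^2$. Therefore the vector field
\[
Z=2BS\nabla v+SB\nabla v-\langle S,B\rangle\nabla v
\]
satisfies
\[
\dv Z=3T+3U+4G+\tfrac23\varepsilon|\nabla v|^2,\qquad \langle Z,z\rangle=3U-v^2d_1|z|^2 .
\]
It follows that $\dv(Z/v)=v\big(3\tr(SH^2)+d_1|z|^2+4\tau q+\frac23\varepsilon|z|^2\big)$. Integrate and apply \eqref{q}.
\end{proof}

\section{Auxiliary results}

The estimates in this section hold for every homogeneous metric with $\sigma>0$. Let
\[
D_l=\int v^l|z|^2,\qquad V=\int(v-1)^2,\qquad m=\int v^2=1+V .
\]
We write $V=V_1+V_2$, where $V_1$ and $V_2$ are the squared $L^2$ norms of the components of $v$ in $\mathcal H_1$ and in $\bigoplus_{l\ge2}\mathcal H_l$.

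\begin{lemma}\label{Lmom}
{\rm(a)} $4V_1+9V_2\le1$, and so $V\le1/4$. If $\lambda\ge2\sigma$ then $V\le1/9$.

{\rm(b)} $mD_0\le5D_2$, \ $D_0\le3D_1$, \ and \ $D_0+11D_2\le12D_1$.
\end{lemma}

\begin{proof}
Multiplying \eqref{V} by $v^{l-2}$ and integrating, for $l=0,1,2$, gives
\[
D_0=\sigma\Big(1-\rho\int v^{-2}\Big),\qquad 3D_1=\sigma\Big(1-\rho\int v^{-1}\Big),\qquad 5D_2=\sigma(m-\rho).
\]
By \eqref{spec}, $5(\lambda V_1+2\sigma V_2)\le5D_2\le\sigma(1+V)$. This proves (a).

Jensen's inequality gives $\int v^{-2}\ge1/m$ and $\int v^{-2}\ge\int v^{-1}\ge1$. The first two inequalities in (b) follow, and so does $\rho\le1$. Finally, since $\int v=1$ and $2v^{-1}-v^{-2}\le1$,
\[
15D_2-12D_1+D_0=\sigma\int(v-1)^2\big(3+\rho(2v^{-1}-v^{-2})\big)\le4\sigma V\le4D_2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{Lsup}
We have $v\le M:=1.492+1.9\sqrt V$. This number satisfies
\begin{equation}\label{M1}
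M<5/2,\qquad m<M\le2m,\qquad M^2\le4.8\,m .
\end{equation}
If $V\le1/9$, it also satisfies $M^2\le4.1\,m$ and $m\ge0.52\,M$.
\end{lemma}

\begin{proof}
By \eqref{V}, $\Delta v+\frac\sigma2v\ge0$. Hence $e^{\sigma t/2}e^{t\Delta}v$ is nondecreasing in $t$. Take $t=4/(5\sigma)$ and let $K$ be the heat kernel at this time. Since $g$ is homogeneous, \eqref{spec} gives, at every point $p$,
\[
\int\big(K(p,\cdot)-1\big)^2=\tr e^{2t\Delta}-1\le\sum_{l\ge1}(l+1)^2e^{-2l(l+2)/5}<1.62 .
\]
Therefore
\[
v(p)\le e^{2/5}\Big(1+\int(K(p,\cdot)-1)(v-1)\Big)\le1.492\,\big(1+\sqrt{1.62\,V}\big)\le M .
\]
The remaining claims concern $w=\sqrt V\in[0,1/2]$. The first two in \eqref{M1} are immediate, since $2m-M=2w^2-1.9w+0.508>0$. The ratio $M^2/m$ increases with $w$, and is less than $4.07$ at $w=1/3$ and less than $4.78$ at $w=1/2$. The ratio $M/m$ increases on $[0,1/3]$ and is less than $1.92$ at $w=1/3$.
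\end{proof}

\begin{lemma}\label{Lquartic}
$\ \frac32\int v^2|z|^4\le I+\frac56\sigma D_2$.
\end{lemma}

\begin{proof}
Let $W=v|z|^2$. By Lemma \ref{Lbasic}, $I=-2\int B(z,\nabla v)$. On the other hand,
\[
\dv(W\nabla v)=2B(z,\nabla v)+\tfrac53W\Delta v-W^2 .
\]
So $I=\int(\frac53W\Delta v-W^2)$. Now use $\Delta v\ge\frac32W-\frac\sigma2v$, which follows from \eqref{V}.
\end{proof}

\section{Metrics of nonnegative sectional curvature}

In this section we prove Theorem \ref{T2}. We scale $g$ so that $\mu_1+\mu_2+\mu_3=3$, and define $r\ge0$, $\kappa$, $\delta$ and $R$ by
\begin{equation}\label{par}
\sum(\mu_i-1)^2=6r^2,\qquad \kappa=1-r^2,\qquad |E|^2=24\,\delta\kappa^2,\qquad R=r+\frac{\delta\kappa}{24}.
\end{equation}
Then $\sigma=3\kappa$, so $r<1$. The metric is round exactly when $r=0$. We first give a criterion which makes no assumption on the sectional curvature.

\begin{proposition}\label{Pcrit}
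Suppose that $r>0$. For $\theta\in(0,1)$ let
\[
\nu=\frac{\theta}{M^2},\qquad \Theta=\max\Big\{1,\frac{(1-\theta m/M)^2}{1-\theta}\Big\}.
\]
Then $v=1$, provided that for some $\theta$
\begin{align}
8\nu m&>\tfrac53\delta\kappa+\Theta R^2,\label{high}\\
3.89\,(1-\theta)\,r^2&>\kappa\big(\tfrac54\delta+\tfrac32\Theta R^2\big).\label{low}
\end{align}
\end{proposition}

\begin{proof}
Let $\omega=1-\nu v^2$, so that $1-\theta\le\omega\le1$. Let $n_i=\mu_j-\mu_k$ and $c_i=\mu_in_i$.

\emph{Step 1: completing squares.} We have $\sum c_i=0$, and by Lemma \ref{LA}(c)
\[
c_j\mu_j-c_k\mu_k=3E(e_i,e_i)+3\kappa(\mu_i-1).
\]
So Lemma \ref{Lconv}(b) allows us to replace $E(z,z)$ in \eqref{O} by $\frac13\sum c_ih_iz_i-\kappa\sum(\mu_i-1)z_i^2$. Put
\[
f_i=h_i+\frac{c_iz_i}{12},\qquad \eta=\frac1{216}\sum c_i^2,\qquad P_i=\kappa(\mu_i-1)+\frac{c_i^2}{72}-\eta .
\]
Then $P$ is traceless and
\begin{equation}\label{sq}
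0=\nu I+\int\omega\Big(|d|^2+2\sum f_i^2-\eta|z|^2-P(z,z)\Big).
\end{equation}
By Lemma \ref{LA}(c) and \eqref{three},
\[
\eta=\frac{\delta\kappa^2}{12},\qquad |P|\le\sqrt6\,\kappa r+\frac{18\,\delta\kappa^2}{72\sqrt6}=\sqrt6\,\kappa R .
\]
The function $\psi(v)=(1-v/m)(1-\nu mv)$ satisfies $\psi-v\psi'=\omega$. By Lemma \ref{Lconv}(a),
\[
\int\omega\big(|d|^2-P(z,z)\big)=\int\Big(\omega|d|^2-\psi\sum P_id_i\Big)\ge-\frac{|P|^2}4\int\frac{\psi^2}{\omega}.
\]
The function $t\mapsto(1-\nu mt)^2/(1-\nu t^2)$ is convex on $[0,M]$, being the square of an affine function divided by a positive concave one. Its maximum there is therefore $\Theta$. Since $\int(1-v/m)^2=V/m$, we get $\int\psi^2/\omega\le\Theta V/m$. Multiplying \eqref{sq} by $m$ and using $mD_0\le5D_2$, we arrive at
\begin{equation}\label{step1}
0\ge\nu mI-\tfrac5{12}\delta\kappa^2D_2-\tfrac32\Theta\kappa^2R^2V+2(1-\theta)\,m\int\sum f_i^2 .
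\end{equation}

\emph{Step 2: testing against linear functions.} Write the component of $v$ in $\mathcal H_1$ as $2\sqrt{V_1}\,y_0$, where $y_0$ is a linear function of norm one on $\mathbb R^4$. Let $y_i=X_iy_0$. Then $y_0,\dots,y_3$ are orthonormal coordinates on $\mathbb R^4$, and $\int y_i^2=1/4$. By \eqref{conn},
\[
vf_i=\tfrac12(e_je_k+e_ke_j)v-\tfrac12n_i\big(1-\tfrac{\mu_i}6\big)e_iv .
\]
The operators on the right preserve each $\mathcal H_l$, and $e_je_k+e_ke_j$ vanishes on $\mathcal H_1$. Hence
\[
\int vf_iy_i=-\tfrac14n_iw_i\sqrt{V_1},\qquad w_i=\sqrt{a_i}\,\big(1-\tfrac{\mu_i}{6}\big)=\sqrt{a_i}\,\big(\tfrac12+\tfrac{b_i}3\big).
\]
The arithmetic-geometric mean inequality and Lemma \ref{LA}(a) give $w_i^2\ge\frac23b_1b_2b_3\ge\frac23\kappa$. Since $\sum n_i^2=18r^2$, we can define $Y$ by $\sum n_i^2y_i^2=\frac92r^2(1+Y)$. Applying the Cauchy--Schwarz inequality to $\int v\sum n_iy_if_i$ we obtain
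\begin{equation}\label{CS}
3r^2\kappa V_1\le\int\sum f_i^2\cdot\int v^2(1+Y).
\end{equation}

The function $Y$ is the restriction of the quadratic form with eigenvalues $-1$ and $4n_i^2/(18r^2)-1$. These add up to zero. By \eqref{three} they are at most $5/3$ and their squares add up to $4$. For a traceless quadratic form, $\int Y^2$ is one twelfth of the sum of the squared eigenvalues. So $Y\in\mathcal H_2$, $Y\le5/3$ and $\int Y^2=1/3$. Therefore
\[
\int v^2(1+Y)=m+2\int(v-1)Y+\int(v-1)^2Y\le m+2\sqrt{V_2/3}+\tfrac53V .
\]
Since $2\sqrt{V_2/3}\le\frac14+\frac43V_2$, Lemma \ref{Lmom}(a) gives
\[
\int v^2(1+Y)-1.54\,m\le-0.29+1.13\,V_1+2.46\,V_2\le0 .
\]
Now \eqref{CS} yields $2m\int\sum f_i^2\ge3.89\,r^2\kappa V_1$.

\emph{Step 3: conclusion.} Inserting this in \eqref{step1},
\[
0\ge\nu mI-\tfrac5{12}\delta\kappa^2D_2-\tfrac32\Theta\kappa^2R^2V+3.89\,(1-\theta)r^2\kappa V_1 .
\]
Expand $v-1$ in orthonormal eigenfunctions of $-\Delta$, each lying in some $\mathcal H_l$. By \eqref{I}, the right side is a diagonal quadratic form in the coefficients. On $\mathcal H_1$ we have $\sigma\le\lambda\le3$, so the diagonal entry is at least
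\[
\kappa\Big(3.89\,(1-\theta)r^2-\kappa\big(\tfrac54\delta+\tfrac32\Theta R^2\big)\Big).
\]
For $l\ge2$ the eigenvalue $\Lambda$ is at least $6\kappa$, and the entry is
\[
\tfrac23\nu m\Lambda(\Lambda-3\kappa)-\tfrac5{12}\delta\kappa^2\Lambda-\tfrac32\Theta\kappa^2R^2\ \ge\ \frac{\Lambda\kappa}4\Big(8\nu m-\tfrac53\delta\kappa-\Theta R^2\Big).
\]
All entries are positive by \eqref{high} and \eqref{low}. Hence $v=1$.
\end{proof}

We are now in a position to prove Theorem \ref{T2}.

\begin{proof}[Proof of Theorem \ref{T2}]
Since $\Sp^3$ has no flat metric, $\sigma>0$. By Lemma \ref{LA},
\begin{equation}\label{del}
\delta\le\frac{r^2}{(1-r)^2},\qquad \delta\le\frac1{20}+\frac{r^2}3,\qquad \delta\le\frac14 .
\end{equation}
Using these bounds on $(0,\frac15]$, $[\frac15,\frac12]$ and $[\frac12,1)$ respectively, we see that $\delta\kappa\le\frac38r$. So $R^2<1.032\,r^2$. By \eqref{M1},
\[
8\nu m\ge\tfrac53\theta,\qquad \Theta\le1+\frac{\theta^2}{4(1-\theta)} .
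\]
We check \eqref{high} and \eqref{low} in three cases.

\emph{Case $r^2\le1/4$.} Take $\theta=\delta\kappa+\frac23r^2\le\frac3{10}$. Then $\Theta<1.033$ and $\Theta R^2<\frac{16}{15}r^2<\frac{10}9r^2$, which gives \eqref{high}. Since $1-\theta\ge\kappa(1-\delta)$, inequality \eqref{low} follows from
\[
\delta\Big(3.89+\frac5{4r^2}\Big)<2.29 .
\]
For $r\le1/5$ the first bound in \eqref{del} shows that the left side is less than $2.2$. For $1/5\le r\le1/2$ the second bound majorizes it by a convex function of $r^2$, whose values at the endpoints are less than $2.23$ and $1.19$.

\emph{Case $1/4\le r^2\le4/7$.} Take $\theta=\frac14\kappa+\frac34r^2\le\frac{15}{28}$. Then $\Theta<1.16$ and $\Theta R^2<1.2\,r^2<\frac54r^2$, which gives \eqref{high}. We have $1-\theta=\frac14+\frac12\kappa\ge\frac56\kappa$ and $\delta\le r^2$. So \eqref{low} follows from $3.89\cdot\frac56>1.25+1.8$.

\emph{Case $r^2\ge4/7$.} Here $\lambda=3-\frac34r^2\ge2\sigma$, so $V\le1/9$. Take $\theta=2/3$. The last part of Lemma \ref{Lsup} gives $8\nu m>1.3$ and $\Theta<1.29$. Since $R\le r+\kappa/96$, we have $R^2\le r^2+\kappa/40$. The right side of \eqref{high} is then at most
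\[
\tfrac5{12}\kappa+1.29\,(r^2+\kappa/40)\le1.29\,(r^2+\kappa)=1.29 .
\]
After division by $r^2$, the left side of \eqref{low} exceeds $1.29$ and the right side is at most $\frac37(\frac{35}{64}+2)<1.1$.

In each case Proposition \ref{Pcrit} shows that $v$, and hence $u$, is constant.
\end{proof}

\section{Berger metrics}

In this section we prove Theorem \ref{T1}. For $x\le4/3$ it is a special case of Theorem \ref{T2}, and for $x\ge4$ the scalar curvature is nonpositive. So we may assume that $1<x<4$. We return to the notation of Lemma \ref{LBerger} and let
\[
\alpha=\varepsilon/x\in(0,3),\qquad t=\alpha/9,\qquad \nu=t^2/9 .
\]
Then $\sigma=x(3-\alpha)$. By Lemma \ref{Lsup}, $tv<5/6$, and so $\nu v^2\le tv/10$.

With $N=2h_1^2+\frac12(d_2-d_3)^2$ we have
\[
|H|^2=\tfrac32d_1^2+2(h_2^2+h_3^2)+N,\qquad 3\tr(SH^2)=\tfrac32d_1^2+h_2^2+h_3^2-N .
\]
We add $t$ times \eqref{second} to \eqref{O}. In terms of
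\[
p=2-2\nu v^2+tv,\qquad \beta=\alpha(1-\nu v^2)+12tv,
\]
the result is
\begin{equation}\label{sum}
\begin{aligned}
0={}&\tfrac23\varepsilon tD_1+\int(1-\nu v^2-tv)N\\
&+\nu I+\int\Big(\tfrac32(1-\nu v^2+tv)d_1^2+tv|z|^2d_1\Big)\\
&+\int\Big(p\,(h_2^2+h_3^2)+x\beta\,S(z,z)\Big).
\end{aligned}
\end{equation}

The coefficient of $N$ is positive, and the coefficient of $d_1^2$ is at least $3/2$. By Lemma \ref{Lquartic}, the second line of \eqref{sum} is at least
\[
\nu I-\frac{t^2}6\int v^2|z|^4\ge-\frac5{54}t^2\sigma D_2 .
\]

For the third line, note that $p\ge2+\frac45tv$ and $0<\beta\le3+12tv\le5p$. Hence $\gamma=3-\sqrt{9-\beta/p}$ is a smooth function of $v$ with values in $(0,1]$, and $p\gamma(6-\gamma)=\beta$. Expanding $(h_2+\gamma\tau z_2)^2+(h_3-\gamma\tau z_3)^2\ge0$ gives
\[
h_2^2+h_3^2\ge-2\gamma\tau q-x\gamma^2\big(\tfrac23|z|^2-S(z,z)\big).
\]
We multiply by $p$, integrate, and apply \eqref{q} with $\phi=p\gamma$. The terms in $S(z,z)$ cancel, so the third line of \eqref{sum} is at least $-\frac23x\int p\gamma^2|z|^2$. Now $p\gamma^2=\beta\gamma/(6-\gamma)\le\beta/5$, and therefore
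\[
p(6-\gamma)^2=36p-2\beta-p\gamma^2\ge36p-\tfrac{11}5\beta\ge72-\tfrac{11}5\alpha .
\]
Since $\beta\le\alpha(1+\frac43v)$, it follows that
\[
\tfrac23p\gamma^2=\frac{2\beta^2}{3p(6-\gamma)^2}\le\frac{\alpha^2(1+\frac43v)^2}{108-3.3\,\alpha}.
\]

Substituting these estimates in \eqref{sum} and dividing by $x\alpha^2$,
\[
\frac2{27}D_1\le\frac{5(3-\alpha)}{4374}D_2+\frac{D_0+\frac83D_1+\frac{16}9D_2}{108-3.3\,\alpha}.
\]
By Lemma \ref{Lmom}(b), $D_2\le\frac{12}{11}D_1$ and
\[
D_0+\tfrac{16}9D_2=\tfrac{16}{99}(D_0+11D_2)+\tfrac{83}{99}D_0\le\tfrac{49}{11}D_1 .
\]
We conclude that
\[
\frac2{27}D_1\le\Big(\frac{3-\alpha}{800}+\frac{235}{33\,(108-3.3\,\alpha)}\Big)D_1 .
\]
The factor in parentheses is convex on $[0,3]$. It is less than $0.070$ at $\alpha=0$ and less than $0.073$ at $\alpha=3$, while $2/27>0.074$. Therefore $D_1=0$ and $v$ is constant. This proves Theorem \ref{T1}.

\section{Sasakian and locally homogeneous manifolds}

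A metric of constant scalar curvature conformal to $g$ lifts to any covering, so it is enough to identify the universal cover.

\begin{proof}[Proof of Corollary \ref{C1}]
We may assume that $s>0$. In dimension three the planes orthogonal to the Reeb field have curvature $s/2-2$, which is a constant greater than $-3$. S. Tanno \cite{Tanno} proved that a complete simply connected Sasakian manifold of constant $\phi$-sectional curvature greater than $-3$ is a $D$-homothetic deformation of the round sphere. So the universal cover is homothetic to $(\Sp^3,g_x)$ for some $x$. If $x\ne1$ we apply Theorem \ref{T1}. If $x=1$ the metric is Einstein and we apply Obata's theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
The universal cover is homogeneous \cite{Singer}. If it is not compact, the Cheeger--Gromoll splitting theorem shows that it is the product of a line and a surface. The surface has constant curvature, so the product is locally conformally flat, which is excluded. A compact simply connected homogeneous three-manifold is $SU(2)$ with a left-invariant metric (see \cite{MP}). This metric is not round, and Theorem \ref{T2} applies.
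\end{proof}

\section{Appendix: Curvature of homogeneous metrics on $\Sp^3$}

We use the normalization $\sum\mu_i=3$ and the notation \eqref{par}, with $\sigma>0$. As before, $n_i=\mu_j-\mu_k$ and $c_i=\mu_in_i$. If three real numbers $t_i$ add up to zero and $\Sigma=\sum t_i^2$, then
\begin{equation}\label{three}
t_i^2\le\tfrac23\Sigma,\qquad \sum t_i^4=\tfrac12\Sigma^2,\qquad \sum\big(t_i^2-\tfrac13\Sigma\big)^2=\tfrac16\Sigma^2,\qquad \sum(t_j-t_k)^2=3\Sigma .
\end{equation}

\begin{lemma}\label{LA}
{\rm(a)} $\sigma=3\kappa$, \ $\sum n_i^2=18r^2$, \ $\lambda=3-\frac34r^2$, \ and \ $b_1b_2b_3\ge\kappa$.

{\rm(b)} $\delta\le r^2/(1-r)^2$.

{\rm(c)} $\sum c_i^2=18\,\delta\kappa^2$ \ and \ $c_j\mu_j-c_k\mu_k=3E(e_i,e_i)+3\kappa(\mu_i-1)$.

{\rm(d)} If the sectional curvature is nonnegative, then $\delta\le\frac14$ and $\delta\le\frac1{20}+\frac{r^2}3$.
\end{lemma}

\begin{proof}
The three equalities in (a) follow from \eqref{sig} and \eqref{three}, since $2b_i=3-\mu_i$. Let $\Pi=\mu_1\mu_2\mu_3$. By \eqref{conn}, $|\Ric|^2=4(\sigma^2-6\Pi)$, so $|E|^2=24(\kappa^2-\Pi)$. That is, $\Pi=\kappa^2(1-\delta)$. Hence
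\[
8b_1b_2b_3=\prod(\mu_j+\mu_k)=9\kappa-\Pi\ge8\kappa .
\]

With $t_i=\mu_i-1$ we have $E(e_i,e_i)=2(t_i^2-2r^2)-2t_i$. By \eqref{three}, $|E|\le2\sqrt6\,(r^2+r)$, which is (b).

For (c), note that $2c_i=E(e_k,e_k)-E(e_j,e_j)$, so $\sum c_i^2=\frac34|E|^2$. Both sides of the second formula are equal to $6\mu_j\mu_k-\sigma(\mu_j+\mu_k)$.

Finally, the plane orthogonal to $e_i$ has curvature $\sigma-2\mu_j\mu_k$. The product of these three curvatures is
\[
-\sigma^3+12\sigma\Pi-8\Pi^2=\kappa^3\big(9(1-4\delta)-8\kappa(1-\delta)^2\big).
\]
If it is nonnegative, then $\delta\le1/4$ and $8\kappa(1-\delta)^2\le9(1-4\delta)$. On the other hand,
\[
8\big(\tfrac{23}{20}-3\delta\big)(1-\delta)^2-9(1-4\delta)=\tfrac15(1-16\delta)^2+6\delta^2(1-4\delta)\ge0 .
\]
Therefore $\kappa\le\frac{23}{20}-3\delta$, which is the last inequality in (d).
\end{proof}

\end{document}
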